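\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bd{\partial}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}

\title{Billiard tables with and without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Bialy and Tsodikovich proved that a billiard table with rotational symmetry of order $k$ and an invariant curve of $k$-periodic orbits is a disc. They also proved that a rotationally symmetric Minkowski billiard, played in the unit ball of its own norm, is totally integrable only if the table is an ellipse. We extend the first result to all norms with the given symmetry. From the second we remove both the symmetry and the relation between the table and the norm: a planar Minkowski billiard is totally integrable if and only if, in suitable linear coordinates, the table and the dual unit ball are discs. This answers a question of Ostrover. We then show that symmetry of order $m$ and an invariant curve of $q$-periodic orbits force a Birkhoff table to be a disc exactly when $q$ divides $m$. Finally, for every $n$ we construct smooth non-elliptic Birkhoff tables with $n$ rational caustics.
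\end{abstract}

\section{Introduction and Main Results}
\subsection{Background}
We call a planar convex body \emph{regular} if its boundary is $C^1$-smooth and contains no segment. We write $|K|$ and $L_K$ for the Euclidean area and perimeter of $K$, and $R_\theta$ for the rotation by $\theta$.
\begin{enumerate}
\item \textbf{Minkowski billiards} \cite{GT}. Let $N$ be a norm on $\R^2$, not necessarily symmetric, with regular unit ball $U$. The dual ball $T=U^\circ$ is then regular, $N$ is its support function, and $\nabla N(v)$ is the point of $\bd T$ with outer normal $v$. Let the table $K$ be a regular body, and let $\gamma:\R/\Z\to\bd K$ be a counterclockwise $C^1$ parametrization with $\dot\gamma\ne0$. Put
\[H(x,y)=N(\gamma(y)-\gamma(x)),\qquad x\le y\le x+1.\]
The billiard map $F:(x,-\bd_1H(x,y))\mapsto(y,\bd_2H(x,y))$ acts on the cylinder
\[\cA=\{(x,s): -N(-\dot\gamma(x))<s<N(\dot\gamma(x))\}\]
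and preserves the area $d\mu=dx\,ds$. Birkhoff billiards correspond to the Euclidean norm.

\item \textbf{Invariant curves.} By an \emph{invariant curve} we mean an $F$-invariant graph $s=\sigma(x)$ of a continuous function. By Birkhoff's theorem, every rotational invariant curve of a smooth twist map has this form. We call an invariant curve \emph{periodic} if all its points are periodic. For Birkhoff billiards, the envelope of the corresponding chords is called a rational caustic. The billiard is \emph{totally integrable} if $\cA$ is a union of pairwise disjoint invariant curves.
\end{enumerate}

\subsection{Formulation of the Results}
Bialy and Tsodikovich \cite{BT} studied $C^2$ tables with a symmetry of order $k\ge3$ and a periodic curve of period $k$. They treated two norms. For the Euclidean norm the table is a disc \cite[Theorem 1]{BT}. For the norm with $U=K$ the order of symmetry is multiplied by $1$, $2$ or $4$ \cite[Theorem 4]{BT}. Both statements are cases of a single criterion. Recall that a linear map of order $k\ge 3$ generates, in suitable coordinates, the same group as $R_{2\pi/k}$.

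\begin{theorem}\label{thm sym}
Let $K$ and $U$ be regular bodies invariant under $R_{2\pi/k}$, where $k\ge2$, and let $0<r<k$ be an integer. The Minkowski billiard in $K$ has a periodic curve of rotation number $\frac rk$ if and only if
\[R_{\frac\pi2+\frac{\pi r}k}K=\lambda U\quad\text{for some }\lambda>0.\]
\end{theorem}

Thus, up to dilation, every norm with this symmetry has exactly one symmetric table carrying such a curve. This answers Question 2 of \cite{BT}. If $U$ is a disc, so is $K$. If $U=K$, the condition says that $K$ is invariant under $R_{\pi/2+\pi r/k}$. For $r$ coprime to $k$, this rotation and $R_{2\pi/k}$ generate a group of order $4k$, $2k$ or $k$, according as $k$ is odd, $k\equiv0$ or $k\equiv2\pmod4$.

\subsection{Total Integrability}
Bialy \cite{B93} proved that the disc is the only totally integrable Birkhoff table. Effective versions appear in \cite{B15}, and analogues for symplectic and outer billiards in \cite{BB,Bout}. For Minkowski billiards, \cite[Theorem 5]{BT} shows that total integrability forces an ellipse, provided that $U=K$ and that $K$ has a linear symmetry of order at least $3$. Whether the symmetry is needed is Question 1 of \cite{BT}. It reappears, attributed to Ostrover, in the recent problem list \cite{Open}. We show that neither assumption is needed.

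\begin{theorem}\label{thm total}
For regular $K$ and $U$ the following are equivalent.
\begin{enumerate}
\item[(a)] The Minkowski billiard is totally integrable.
\item[(b)] Some family of pairwise disjoint invariant curves covers almost all of $\cA$.
\item[(c)] In suitable linear coordinates $K$ is a disc and $N(v)=|v|+\langle b,v\rangle$ with $|b|<1$.
\end{enumerate}
More precisely, choose coordinates in which $K$ has the least perimeter among its images under $\mathrm{SL}(2,\R)$, and put $D=\max H$. Then every measurable union $Y$ of pairwise disjoint invariant curves satisfies
\begin{equation}\label{eq effective}
\mu(\cA\setminus Y)\ \ge\ \frac{L_K^2L_T^2-16\pi^2|K||T|}{8\pi^2D}.
\end{equation}
\end{theorem}

The linear term in (c) has no effect on trajectories. The unit ball of the norm in (c) is an ellipse of eccentricity $|b|$, so it is a disc only for $b=0$. We obtain:

\begin{corollary}
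The Minkowski billiard in the regular unit ball of its own norm is totally integrable if and only if the norm is Euclidean.
\end{corollary}

Theorem \ref{thm total} contains the result of \cite{B93}. It also contains that of \cite{BB}, because the square of a symplectic billiard map is a Minkowski billiard map \cite{ACT}. Those proofs follow Hopf's method and use second derivatives. Ours needs only $C^1$ boundaries and compares Mather's $\alpha$-function with that of a disc. It borrows three ideas: the affine normalization of \cite{BB}, the test configurations equally spaced in the normal angle used in \cite{BBS}, and the link between average action and Mather's functions studied by Siburg \cite{Si}.

\subsection{Limits of Rigidity}
In \cite[Theorem 1]{BT} the period equals the order of symmetry. The next theorem decides all other pairs.

\begin{theorem}\label{thm range}
Let $m\ge1$ and let $\frac pq\in(0,1)$ be in lowest terms. Consider the regular Birkhoff tables that are invariant under $R_{2\pi/m}$ and have a periodic curve of rotation number $\frac pq$. If $q$ divides $m$, all of them are discs. Otherwise, every $C^\infty$-neighborhood of the unit disc contains such a table which is not an ellipse.
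\end{theorem}

Without prescribed symmetry, tables with one periodic curve were constructed in \cite{In,BZ,KZ}. Several curves are harder to keep. It is pointed out in \cite{BT} that examples with coexisting periodic curves, available for Minkowski billiards, were missing for Birkhoff billiards. Question 4.7 of \cite{BMMT} asks whether a table other than an ellipse can have even two rational caustics. The results known to us go in the direction of rigidity: see \cite{KK} for deformations of the circle with two caustics, and \cite{Hu} and its references for infinite families of caustics near an ellipse. We answer the question affirmatively.

\begin{theorem}\label{thm many}
Fix a non-circular ellipse and numbers $0<\omega_1<\dots<\omega_n<\frac12$. There is $\varepsilon>0$ with the following property. Let $\frac{p_i}{q_i}$ be fractions in lowest terms with $|\frac{p_i}{q_i}-\omega_i|<\varepsilon$ and $q_i>1/\varepsilon$. Then every $C^\infty$-neighborhood of the ellipse contains a centrally symmetric, non-elliptic Birkhoff table with periodic curves of all the rotation numbers $\frac{p_1}{q_1},\dots,\frac{p_n}{q_n}$.
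\end{theorem}

Sections \ref{sec sym}--\ref{sec many} contain the proofs of Theorems \ref{thm sym}--\ref{thm many}, in this order. Section \ref{sec open} records what remains open.

\section{Symmetric tables - proof of Theorem \ref{thm sym}}\label{sec sym}
We begin with two classical facts, which we need in $C^1$ regularity.

\begin{lemma}\label{lem twist}
On $x<y<x+1$, the function $-\bd_1H$ strictly decreases in $y$, and $\bd_2H$ strictly increases in $x$. The map $F$ is an area preserving homeomorphism of $\cA$.
\end{lemma}
\begin{proof}
We have $-\bd_1H=\langle\nabla N(\gamma(y)-\gamma(x)),\dot\gamma(x)\rangle$. As $y$ goes from $x$ to $x+1$, the chord turns strictly monotonically from the direction $\dot\gamma(x)$ to $-\dot\gamma(x)$. So $\nabla N$ moves injectively along $\bd T$ from the maximum of $\langle\cdot,\dot\gamma(x)\rangle$ to its minimum. Hence $-\bd_1H$ strictly decreases from $N(\dot\gamma(x))$ to $-N(-\dot\gamma(x))$. The same argument applies to $\bd_2H$.

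Therefore $(x,y)\mapsto(x,-\bd_1H)$ and $(x,y)\mapsto(y,\bd_2H)$ are homeomorphisms onto the lift of $\cA$. Under either of them, the image of a rectangle $[x_1,x_2]\times[y_1,y_2]$ has area
$H(x_2,y_2)-H(x_1,y_2)-H(x_2,y_1)+H(x_1,y_1)$.
\end{proof}

On an invariant curve $s=\sigma(x)$, the map $F$ induces an increasing homeomorphism $f:\R\to\R$ with $x<f(x)<x+1$. Let $\rho$ be its rotation number. We call $c=\int_0^1\sigma$ the \emph{class} of the curve.

\begin{lemma}\label{lem calib}
There is a constant $a$ such that
\begin{equation}\label{eq calib}
H(x,y)\le a+\int_x^y\sigma\qquad\text{for all }x\le y\le x+1,
\end{equation}
with equality exactly when $y=f(x)$. In particular, the average of $H$ along every orbit on the curve is $a+c\rho$.
\end{lemma}
\begin{proof}
Put $G(x,y)=H(x,y)-\int_x^y\sigma$. Then $\bd_2G=\bd_2H(x,y)-\bd_2H(f^{-1}(y),y)$. By Lemma \ref{lem twist}, this is positive for $y<f(x)$ and negative for $y>f(x)$. So $G(x,\cdot)$ has its unique maximum $a(x)$ at $f(x)$. For $x'$ near $x$,
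\[G(x',f(x))-G(x,f(x))\le a(x')-a(x)\le G(x',f(x'))-G(x,f(x')).\]
Both bounds are $o(x'-x)$, since $\bd_1G$ is continuous and vanishes at $(x,f(x))$. Thus $a(x)$ is constant.
\end{proof}

We now prove the theorem. Parametrize $\bd K$ proportionally to Euclidean arc length, so that $H(x+\frac1k,y+\frac1k)=H(x,y)$. We claim that
\begin{equation}\label{eq criterion}
\text{a periodic curve with }\rho=\tfrac rk\text{ exists}\iff H(x,x+\tfrac rk)\text{ is constant.}
\end{equation}
This is the mechanism used in \cite[Section 5]{BT} for $U=K$, and in \cite{Bmag} for magnetic billiards.

Suppose that the curve exists, so that $f^k(x)=x+r$. An orbit $x_0,\dots,x_k$ on it has total action $ka+rc$. The shifted sequence $x_j+\frac1k$ has the same action, so each of its steps gives equality in \eqref{eq calib}. Hence $f(x+\frac1k)=f(x)+\frac1k$, and $\sigma(x)=-\bd_1H(x,f(x))$ is $\frac1k$-periodic. The increasing map $f-\frac rk$ has $k$-th iterate equal to the identity, so it is the identity. Therefore $H(x,x+\frac rk)=a+\frac{rc}k$.

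Conversely, if $H(x,x+\frac rk)$ is constant, differentiation and symmetry give
\[-\bd_1H(x,x+\tfrac rk)=\bd_2H(x,x+\tfrac rk)=\bd_2H(x-\tfrac rk,x).\]
The graph of this function is invariant, with $f(x)=x+\frac rk$. This proves \eqref{eq criterion}.

Finally,
\[H(x,x+\tfrac rk)=N\big((R_{2\pi r/k}-I)\gamma(x)\big)=2\sin\tfrac{\pi r}k\cdot N\big(R_{\pi/2+\pi r/k}\gamma(x)\big).\]
This is constant exactly when the rotated table is a dilate of $U$. Theorem \ref{thm sym} follows.

\medskip\noindent\textbf{Remark.}
The proof of \eqref{eq criterion} uses only the twist property and the symmetry of $H$. It therefore applies to a $C^2$ curve of positive geodesic curvature, invariant under the rotation by $\frac{2\pi}k$ about a point $O$, in the hyperbolic plane or in the open hemisphere centered at $O$. There the distance between a point and its rotated image is a strictly increasing function of the distance to $O$. So a periodic curve of rotation number $\frac rk$ forces a geodesic circle. This settles Question 4 of \cite{BT} for Birkhoff billiards.

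\section{Total integrability - proof of Theorem \ref{thm total}}\label{sec total}
We identify $\R^2$ with $\mathbb C$. The plan is to compute the integral of $H$ over $\cA$ exactly, and to bound its integral over $Y$ from below.

\begin{lemma}[Santal\'o formula]\label{lem santalo}
Regarding $H$ as a function on $\cA$, we have $\int_\cA H\,d\mu=2|K||T|$.
\end{lemma}
\begin{proof}
Let $\xi(u)$ be an arc length parametrization of $\bd T$ with outer unit normal $v(u)$, so that $\dot\xi=iv$. The chord leaving $\gamma(x)$ in the inward direction $v(u)$ has $s=\langle\xi(u),\dot\gamma(x)\rangle$. Hence $d\mu=|\langle iv,\dot\gamma\rangle|\,dx\,du$. Also $H=N(v)\ell$, where $\ell$ is the Euclidean length of the chord. For fixed $u$, Cavalieri's principle gives $\int\ell\,|\langle iv,\dot\gamma\rangle|\,dx=|K|$. Finally, $\int N(v)\,du=\int\langle\xi,v\rangle\,du=2|T|$.
\end{proof}

Replacing $(K,T)$ by $(gK,g^{-\top}T)$, with $g\in\mathrm{SL}(2,\R)$, changes neither $H$ nor the two areas. The perimeter of $gK$ is a proper function of $g$, so we may assume that it is minimal at $g=I$. Its first variation along traceless symmetric matrices vanishes, which gives
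\begin{equation}\label{eq position}
\int_{\bd K}e^{2i\tau}\,d\ell=0.
\end{equation}
Here $e^{i\tau}$ is the outer normal and $d\ell$ is arc length. Let $z(\theta)$ be the point of $\bd K$ with outer normal $e^{i\theta}$, and set
\[M=\frac{L_KL_T}{4\pi},\qquad
B(\delta)=\frac1{2\pi}\int_0^{2\pi}N\big(z(\theta+\delta)-z(\theta-\delta)\big)\,d\theta.\]

\begin{lemma}\label{lem chords}
$\int_0^\pi B(\delta)\sin\delta\,d\delta\ge M$.
\end{lemma}
\begin{proof}
Integrating by parts, and using $dz=ie^{i\tau}d\ell$ and \eqref{eq position}, we get
\begin{align*}
\int_0^\pi\big(z(\theta+\delta)-z(\theta-\delta)\big)\sin\delta\,d\delta
&=\int_0^{2\pi}z(\tau)\sin(\tau-\theta)\,d\tau\\
&=\int_{\bd K}\cos(\tau-\theta)\,ie^{i\tau}d\ell=\frac{L_K}2\,ie^{i\theta}.
\end{align*}
Since $N$ is sublinear,
\[\int_0^\pi N\big(z(\theta+\delta)-z(\theta-\delta)\big)\sin\delta\,d\delta\ge\frac{L_K}2N(ie^{i\theta}).\]
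Average over $\theta$ and apply Cauchy's formula $\int_0^{2\pi}N(e^{i\theta})\,d\theta=L_T$.
\end{proof}

For $c\in\R$, let $\alpha(c)$ be the infimum of the numbers $a$ for which \eqref{eq calib} holds with \emph{some} continuous $1$-periodic $\sigma$ of mean $c$. This is a form of Mather's $\alpha$-function. It is clearly convex. Put $P_\pm=\int_0^1N(\pm\dot\gamma)\,dx$, so that $\mu(\cA)=P_++P_-$, and put $c_-=\max(0,-c)$.

\begin{lemma}\label{lem alpha}
\begin{enumerate}
\item $\alpha(c)\ge c_-$, with equality outside $(-P_-,P_+)$. Also $\alpha(0)\le D$.
\item $\alpha(c)\ge B(\delta)-c\delta/\pi$ for all $\delta\in[0,\pi]$.
\item If an invariant curve has class $c$ and $\alpha'(c)$ exists, then the average of $H$ along each of its orbits is $\Lambda(c):=\alpha(c)-c\alpha'(c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Taking $y=x$ and $y=x+1$ in \eqref{eq calib} gives $a\ge c_-$. If $\sigma\ge N(\dot\gamma)$, the triangle inequality gives \eqref{eq calib} with $a=0$. If $\sigma\le-N(-\dot\gamma)$, then
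\[H(x,y)\le\int_y^{x+1}N(-\dot\gamma)\le-c+\int_x^y\sigma,\]
so $a=-c$ works. For $\sigma=0$ we may take $a=D$.

2. Apply \eqref{eq calib} to the chord from $z(\theta-\delta)$ to $z(\theta+\delta)$ and average over $\theta$. As a function of $\theta$, a primitive of $\sigma$ equals $\frac{c\theta}{2\pi}$ plus a periodic function. So the integral term averages to $c\delta/\pi$.

3. Let $a$ and $\rho$ be as in Lemma \ref{lem calib}. Then $\alpha(c)\le a$. Averaging any inequality of the form \eqref{eq calib}, with mean $c'$, along an orbit on the curve gives $\alpha(c')\ge a+c\rho-c'\rho$. Hence $\alpha(c)=a$ and $\alpha'(c)=-\rho$.
\end{proof}

\begin{lemma}\label{lem key}
We have $\Lambda\le D$ almost everywhere, and $\int_{-P_-}^{P_+}\Lambda\,dc\ge2M^2$.
\end{lemma}
\begin{proof}
By convexity, $\Lambda(c)\le\alpha(0)\le D$. Integration by parts and item 1 of Lemma \ref{lem alpha} give
\[\int_{-P_-}^{P_+}\Lambda\,dc=2\int_{-P_-}^{P_+}\alpha\,dc-P_-^2=2\int_\R(\alpha-c_-)\,dc\ge2\int_{-2M}^{2M}\alpha\,dc-4M^2.\]
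Substitute $c=2M\cos\delta$, and use item 2 and Lemma \ref{lem chords}:
\[\int_{-2M}^{2M}\alpha\,dc\ge2M\int_0^\pi B(\delta)\sin\delta\,d\delta-\frac{4M^2}\pi\int_0^\pi\delta\sin\delta\cos\delta\,d\delta\ge3M^2.\]
In the last step we used that the second integral equals $-\pi/4$.
\end{proof}

Let $Y$ be as in the theorem. Disjoint graphs are ordered, and the area between two of them is the difference of their classes. Hence the class is a measurable function $Y\to(-P_-,P_+)$, and the preimage of any interval has area at most the length of that interval. So this function pushes $\mu|_Y$ forward to a measure $w(c)\,dc$ with
\[0\le w\le1,\qquad\int_{-P_-}^{P_+}(1-w)\,dc=\mu(\cA\setminus Y).\]
Since $\mu|_Y$ is invariant, the integral of $H$ over $Y$ equals the integral of its orbit averages. Lemmas \ref{lem santalo}, \ref{lem alpha} and \ref{lem key} now give
\[2|K||T|\ge\int_YH\,d\mu=\int_{-P_-}^{P_+}\Lambda w\,dc\ge2M^2-D\,\mu(\cA\setminus Y).\]
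This is \eqref{eq effective}.

If (b) holds, then $L_K^2L_T^2\le(4\pi|K|)(4\pi|T|)$. By the isoperimetric inequality, both $K$ and $T$ are discs. After a dilation of the coordinates $T$ has radius $1$, and (c) follows with $b$ the center of $T$. If (c) holds and $\gamma$ has constant speed, the graphs $s=\mathrm{const}+\langle b,\dot\gamma(x)\rangle$ are invariant and fill $\cA$, which gives (a). Clearly (a) implies (b). Theorem \ref{thm total} is proved.

\section{One periodic curve - proof of Theorem \ref{thm range}}\label{sec range}
If $q$ divides $m$, apply Theorem \ref{thm sym} with $k=q$. For the other case we set up a deformation scheme, which also serves for Theorem \ref{thm many}.

We use Hamilton's tame category \cite{Ha}, and write $\|\cdot\|_s$ for the $C^s$ norm. Products, compositions and the inversion of circle diffeomorphisms are smooth tame operations. We need two further results.
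\begin{itemize}
\item[(H1)] If a smooth tame family of linear maps has a continuous tame family of inverses, then the family of inverses is smooth tame \cite[II.3.1.1]{Ha}.
\item[(H2)] Let $\mathcal F$ be a smooth tame map from an open subset of a tame Fr\'echet space to another such space. If $D\mathcal F$ has a smooth tame family of right inverses, then $\mathcal F$ maps each neighborhood of a point onto a neighborhood of its image. If these inverses are two-sided, then $\mathcal F$ has smooth tame local inverses \cite[III.1.1.1, III.1.1.3]{Ha}.
\end{itemize}

Describe a table by its smooth $\frac{2\pi}m$-periodic support function $h$, with $h+h''>0$. We use the generating function of Bialy and Mironov \cite{BM},
\[S_h(\varphi,\varphi')=2h(\psi)\sin\delta,\qquad\psi=\frac{\varphi+\varphi'}2,\quad\delta=\frac{\varphi'-\varphi}2\in(0,\pi).\]
Billiard orbits correspond to critical sequences of $\sum S_h(\varphi_j,\varphi_{j+1})$, where $\varphi_j$ is the normal angle of the $j$-th chord. Here $\psi$ is the normal angle at the reflection point, and $\delta$ is the angle between the chord and the boundary. Note that $S_h$ is linear in $h$, and that $\bd_{12}S_h=\frac12(h+h'')\sin\delta>0$.

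Let $h_0$ describe a disc or an ellipse. A \emph{conjugacy} with rotation number $\rho$ is a smooth function $\Phi$ such that $\Phi'>0$, $\Phi(t+\frac1m)=\Phi(t)+\frac{2\pi}m$, and $(\Phi(t+j\rho))_{j\in\Z}$ is an orbit of $h_0$ for every $t$. For $\rho=\frac pq$ in lowest terms, let $P$ be the averaging operator
\[Pg(t)=\frac1q\sum_{j=0}^{q-1}g\Big(t+\frac jq\Big).\]
The next lemma is a Lyapunov--Schmidt reduction. Its linearization at $h_0$ is the familiar Melnikov sum, cf.\ \cite{PR}.

\begin{lemma}\label{lem reduction}
Let $\Phi$ be a conjugacy with rotation number $\frac pq$. For $h$ near $h_0$ there are functions $E(h)$, $w^h>0$ and a diffeomorphism $\Psi^h$, all smooth tame in $h$, with the following properties.
\begin{enumerate}
\item $E(h)$ has periods $\frac1q$ and $\frac1m$, the function $w^h$ has period $\frac1m$, and $\Psi^h(t+\frac1m)=\Psi^h(t)+\frac{2\pi}m$.
\item $E(h_0)$ is constant. If $E(h)$ is constant, then the table $h$ has a periodic curve of rotation number $\frac pq$.
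\item $DE(h)u=P[\,w^h\cdot u\circ\Psi^h\,]$.
\end{enumerate}
For $h=h_0$, the functions $\Psi^h(t)$ and $w^h(t)$ are the values of $\psi$ and $2\sin\delta$ for the pair $(\Phi(t),\Phi(t+\rho))$.
\end{lemma}
\begin{proof}
For $q$-periodic sequences $\eta=(\eta_j)$ near $0$, put
\[W(h,t,\eta)=\frac1q\sum_{j=0}^{q-1}S_h\big(\Phi(t+j\rho+\eta_j),\Phi(t+(j+1)\rho+\eta_{j+1})\big).\]
For $h=h_0$, all constant sequences are critical points. So the Hessian at $\eta=0$ has zero row sums. Its off-diagonal terms come from $\bd_{12}S_{h_0}>0$, so it has the form $-\sum b_j(\eta_{j+1}-\eta_j)^2$ with $b_j>0$. It is therefore nondegenerate on the hyperplane $\sum\eta_j=0$.

For $h$ near $h_0$ and every $t$, the restriction of $W$ to this hyperplane thus has a unique small critical point $\eta(h,t)$. The map $h\mapsto\eta(h,\cdot)$ is smooth tame. Indeed, (H2) applies to the map sending $(h,\eta(\cdot))$ to the pair formed by $h$ and the gradient of $W$ along the hyperplane, since the derivative of this gradient in $\eta$ is multiplication by an invertible matrix function.

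By uniqueness, $\eta_j(h,t)=\eta_0(h,t+j\rho)$, and $\eta_0$ is $\frac1m$-periodic in $t$. Put
\[\Phi^h(t)=\Phi(t+\eta_0(h,t)),\qquad E(h)(t)=W(h,t,\eta(h,t)).\]
Let $\Psi^h(t)$ and $w^h(t)$ be the values of $\psi$ and $2\sin\delta$ for the pair $(\Phi^h(t),\Phi^h(t+\rho))$. Then $E(h)=P[w^h\cdot h\circ\Psi^h]$, which gives item 1. Item 3 follows from the criticality of $\eta$ and the linearity of $S_h$ in $h$.

Finally, $E(h)'(t)=\bd_tW=\sum_j\bd_{\eta_j}W$. So $E(h)$ is constant if and only if $\eta(h,t)$ is an unconstrained critical point for every $t$. In that case the sequences $\Phi^h(t+j\rho)$ are periodic orbits. They fill an invariant graph, because $\Psi^h$ is a diffeomorphism.
\end{proof}

Now let $h_0$ have conjugacies with rotation numbers $\frac{p_i}{q_i}$, $i=1,\dots,n$. We attach the index $i$ to the corresponding objects, and omit the superscript $h$ when $h=h_0$. Let $X_i$ be the space of smooth functions of mean zero with periods $\frac1{q_i}$ and $\frac1m$, and let $\Pi$ denote subtraction of the mean. We must solve
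\[\cE(h):=(\Pi E_1(h),\dots,\Pi E_n(h))=0\qquad\text{in }X=X_1\times\dots\times X_n.\]
Choose smooth $\frac1m$-periodic functions $\chi_i$ with $P_i\chi_i=1$. For $g\in X$, define
\[\cR(h)g=\sum_i\Big(\frac{\chi_ig_i}{w_i^h}\Big)\circ(\Psi_i^h)^{-1}.\]
Since $P_j[\chi_jg_j]=g_j$, we have $D\cE(h)\cR(h)=I+\cT(h)$, where
\begin{equation}\label{eq T}
\begin{gathered}
(\cT(h)g)_j=\Pi P_j\sum_{i\ne j}A_{ji}\cdot g_i\circ\kappa_{ji},\\
\kappa_{ji}=(\Psi^h_i)^{-1}\circ\Psi^h_j,\qquad A_{ji}=w_j^h\cdot\Big(\frac{\chi_i}{w_i^h}\Big)\circ\kappa_{ji}.
\end{gathered}
\end{equation}
Given weights $\lambda_i>0$, put $|g|_s=\max_i\lambda_i^{-s}\|g_i^{(s)}\|_0$. On $X$ this is equivalent to the $C^s$ norm.

\begin{lemma}\label{lem solve}
Assume that the sets $\Psi_i(\operatorname{supp}\chi_i)$ do not cover the circle. Assume also that there are $s_0\ge1$ and $d$ such that, for all $h$ near $h_0$ and all $s>s_0$,
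\begin{equation}\label{eq LY}
\begin{aligned}
|\cT(h)g|_{s_0}&\le\tfrac12|g|_{s_0},\\
|\cT(h)g|_s&\le\tfrac12|g|_s+C_s(1+\|h\|_{s+d})|g|_{s_0}.
\end{aligned}
\end{equation}
Then every neighborhood of $h_0$ contains a solution of $\cE(h)=0$ which is not an ellipse.
\end{lemma}
\begin{proof}
Summing \eqref{eq LY} over the iterates $\cT(h)^lg$ shows that the Neumann series for $\cV(h)=(I+\cT(h))^{-1}$ converges in every $C^s$, and that
\[|\cV(h)g|_s\le2|g|_s+4C_s(1+\|h\|_{s+d})|g|_{s_0}.\]
So $\cV$ is tame. This bound and the identity
\[\cV(h)-\cV(h')=\cV(h)\big(\cT(h')-\cT(h)\big)\cV(h')\]
show that it is continuous. By (H1) it is smooth tame.

Choose points $\psi_1,\dots,\psi_6$, distinct modulo $\frac{2\pi}m$, outside the sets $\Psi_i(\operatorname{supp}\chi_i)$. For $h$ near $h_0$, every function $\cR(h)g$ vanishes at these points. Choose smooth $\frac{2\pi}m$-periodic functions $e_l$ that equal $1$ at $\psi_l$ and $0$ at the other five points. Consider the map
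\[\mathcal F(h)=(\cE(h),h(\psi_1),\dots,h(\psi_6))\in X\times\R^6.\]
Its derivative has the smooth tame family of right inverses
\[(g,y)\mapsto e+\cR(h)\cV(h)\big(g-D\cE(h)e\big),\qquad e=\sum_ly_le_l.\]
By (H2), arbitrarily close to $h_0$ there is a solution of $\cE(h)=0$ that agrees with $h_0$ at $\psi_1,\dots,\psi_5$ but not at $\psi_6$. Two distinct ellipses have at most four common tangents, so this table is not an ellipse.
\end{proof}

To finish the proof of Theorem \ref{thm range}, take $h_0=1$, $n=1$ and $\Phi(t)=2\pi t$. Then $\cT=0$, so only $\chi_1$ has to be found. Since $q$ does not divide $m$, the number $Q=\operatorname{lcm}(m,q)$ is at least $2m$. Let $\chi^0\ge0$ be a smooth $\frac1m$-periodic function whose zero set is $[0,\frac1{2Q}]+\frac1m\Z$. It cannot vanish at both $t$ and $t+\frac1Q$. As $\frac1Q\in\frac1q\Z+\frac1m\Z$, it follows that $P\chi^0>0$. Lemma \ref{lem solve} applies with $\chi_1=\chi^0/P\chi^0$, and Lemma \ref{lem reduction} provides the periodic curve.

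\section{Several periodic curves - proof of Theorem \ref{thm many}}\label{sec many}
We apply Lemma \ref{lem solve} with $m=2$. The idea is that different caustics of an ellipse induce non-proportional angle coordinates on its boundary. We correct each caustic on arcs where its own rescaled coordinate varies most slowly. The side effects on the other caustics are then compositions with contractions, and these are small in a high $C^s$ norm.

\medskip\noindent\textbf{Step 1: the ellipse.}
Let $h_0^2=a_1^2\cos^2\psi+a_2^2\sin^2\psi$ with $a_1>a_2$. We recall some classical facts, see e.g.\ \cite[Section 2]{Hu}. By Joachimsthal's integral, the curves
\[\sin\delta=Jh_0(\psi),\qquad0<\delta<\tfrac\pi2,\qquad0<J<1/a_1,\]
are invariant. Their rotation number $\rho(J)$ is an increasing homeomorphism onto $(0,\frac12)$. The radius of curvature is $a_1^2a_2^2/h_0^3$, so the invariant area form is
\[\sin\delta\,d\delta\,d\ell=\frac{a_1^2a_2^2\,J\,dJ\,d\psi}{h_0\sqrt{1-J^2h_0^2}}.\]
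Hence the dynamics on each curve is $t\mapsto t+\rho(J)$ in the coordinate $\psi=\Psi(t)$ defined by
\begin{equation}\label{eq speed}
\frac{d\psi}{dt}=k(J)\,h_0\sqrt{1-J^2h_0^2},\qquad\Psi(0)=0,\quad\Psi(1)=2\pi,
\end{equation}
where $k(J)>0$ is a normalizing constant. Since $J^2(h_0^2+h_0'^2)\le J^2a_1^2<1$, we have $|d\delta/d\psi|<1$. Thus $\Phi=\Psi-\delta\circ\Psi$ is a conjugacy, and it depends smoothly on $J$.

\medskip\noindent\textbf{Step 2: weights and cutoffs.}
First take $J_1<\dots<J_n$ with $\rho(J_i)=\omega_i$. Let $\nu_i(\psi)$ be the speed \eqref{eq speed} for $J_i$, divided by $\lambda_i$. The ratio $\nu_{i+1}/\nu_i$ is a strictly decreasing function of $h_0^2$. Choose $a_1^2=v_0>v_1>\dots>v_n=a_2^2$, and choose the $\lambda_i$ successively so that $\nu_{i+1}=\nu_i$ where $h_0^2=v_i$. Then, on the open set
\[I_i=\{\psi:v_i<h_0(\psi)^2<v_{i-1}\},\]
we have $\nu_j<\nu_i$ for all $j\ne i$. Fix smooth $\frac12$-periodic functions $\chi_i^0\ge0$ of mean $1$, supported in $\Psi_i^{-1}(I_i)$.

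Now keep $\lambda_i$ and $\chi_i^0$ fixed, and replace $\omega_i$ by $\frac{p_i}{q_i}$, moving $J_i$ accordingly. For small $\varepsilon$, the Riemann sums $P_i\chi_i^0$ are at least $\frac12$. Put $\chi_i=\chi_i^0/P_i\chi_i^0$. Then $P_i\chi_i=1$, and each $C^s$ norm of $\chi_i$ is bounded independently of the fractions. The sets $\Psi_i(\operatorname{supp}\chi_i)$ still lie in $I_i$, so they miss the point $\psi=0$.

For $h=h_0$ we have $\lambda_i\kappa_{ji}'/\lambda_j=(\nu_j/\nu_i)\circ\Psi_j$. With the notation of \eqref{eq T}, set
\[Z_s(h)=1+\max_{i\ne j}\big(\|A_{ji}\|_s+\|\kappa_{ji}'\|_s\big).\]
By compactness there are constants $\vartheta<1$ and $z_s$, independent of the fractions once $\varepsilon$ is small, such that for $h=h_0$
\begin{equation}\label{eq uniform}
\frac{\lambda_i}{\lambda_j}\kappa_{ji}'<\vartheta\ \text{ on }\operatorname{supp}A_{ji},\qquad Z_s(h)<z_s.
\end{equation}
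Fix $s_0\ge1$ with $nz_0\vartheta^{s_0}\le\frac14$. For each choice of the fractions, \eqref{eq uniform} persists for $s\le s_0$ in some neighborhood of $h_0$. From now on, $h$ lies in this neighborhood.

\medskip\noindent\textbf{Step 3: the estimates.}
Differentiate $A\cdot g\circ\kappa$ exactly $s$ times. The leading term is $A\,(\kappa')^s\,g^{(s)}\circ\kappa$. For $l<s$, the coefficient of $g^{(l)}\circ\kappa$ is a sum of products of derivatives of $A$ and $\kappa'$ of total order $s-l$. By interpolation it is at most $C_sZ_{s-l}$. The operators $P_j$ commute with differentiation and do not increase the sup norm, and $\Pi$ does not affect derivatives. So \eqref{eq uniform} gives, for $s\ge s_0$,
\begin{equation}\label{eq main}
|\cT(h)g|_s\le\frac14|g|_s+C_s\sum_{l<s}Z_{s-l}(h)\,\|g\|_l.
\end{equation}
Here $C_s$ depends only on $s$, $n$, $z_0$ and the weights.

The function $g_i$ and all its derivatives have mean zero and period $\frac1{q_i}<\varepsilon$. Hence $\|g_i^{(l)}\|_0\le\varepsilon\|g_i^{(l+1)}\|_0$ for all $l\ge0$. For $s=s_0$, the last term in \eqref{eq main} is therefore at most $C\varepsilon|g|_{s_0}$, with $C$ independent of the fractions. Choosing $\varepsilon\le\frac1{4C}$ gives the first inequality in \eqref{eq LY}.

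Let $s>s_0$. Since $Z_0$ is bounded, interpolation and Young's inequality give, for $l<s$ and any $\tau>0$,
\[Z_{s-l}\|g\|_l\le C_s\big(Z_s\|g\|_0\big)^{1-l/s}\|g\|_s^{l/s}\le\tau|g|_s+C_{s,\tau}Z_s\|g\|_0.\]
By the tameness in Lemma \ref{lem reduction}, $Z_s(h)\le C_s(1+\|h\|_{s+d})$ for some fixed $d$, after shrinking the neighborhood once more. Taking $\tau$ small, depending on $s$, gives the second inequality in \eqref{eq LY}.

Lemmas \ref{lem solve} and \ref{lem reduction} now prove Theorem \ref{thm many}. The $n$ caustics obtained are $C^\infty$-close to confocal ellipses, so they are smooth and convex.

\section{Open Questions}\label{sec open}
\begin{enumerate}
\item Suppose that a smooth Minkowski billiard is foliated by invariant curves only near the boundary of $\cA$. Must $K$ and $U$ both be ellipses? For the Euclidean norm, a proof of this form of the Birkhoff conjecture is given in the recent preprints \cite{OAI}. Our proof of Theorem \ref{thm total} uses the whole cylinder and does not reach this statement.
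\item Theorem \ref{thm many} requires large denominators. Which finite sets of rationals occur for non-elliptic tables? In particular, does $\{\frac12,\frac13\}$ occur?
\item Can the tables in Theorem \ref{thm many} be analytic, have a symmetry of order $m\ge3$, or carry infinitely many rational caustics?
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{Open} B.~Albach et al. Open problems in billiards and quantitative symplectic geometry. arXiv:2602.12896.
\bibitem{ACT} P.~Albers, A.~Chavez Caliz, S.~Tabachnikov. Symplectic billiards as Minkowski billiards. arXiv:2607.05986.
\bibitem{BB} L.~Baracco, O.~Bernardi. Totally integrable symplectic billiards are ellipses. \emph{Adv. Math.} 454 (2024).
\bibitem{BBS} S.~Baranzini, M.~Bialy, A.~Sorrentino. Isoperimetric-type inequalities for Mather's $\beta$-function of convex billiards. arXiv:2509.06915.
\bibitem{BZ} Y.~Baryshnikov, V.~Zharnitsky. Sub-Riemannian geometry and periodic orbits in classical billiards. \emph{Math. Res. Lett.} 13 (2006), 587--598.
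\bibitem{B93} M.~Bialy. Convex billiards and a theorem by E.~Hopf. \emph{Math. Z.} 214 (1993), 147--154.
\bibitem{B15} M.~Bialy. Effective bounds in E.~Hopf rigidity for billiards and geodesic flows. \emph{Comment. Math. Helv.} 90 (2015), 139--153.
\bibitem{Bout} M.~Bialy. Integrable outer billiards and rigidity. arXiv:2306.12494.
\bibitem{Bmag} M.~Bialy. Magnetic billiards: duality and magnetic Radon property. arXiv:2610.33782.
\bibitem{BM} M.~Bialy, A.~E.~Mironov. The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables. \emph{Ann. of Math.} 196 (2022), 389--413.
\bibitem{BT} M.~Bialy, D.~Tsodikovich. Billiard tables with rotational symmetry. arXiv:2106.06956.
\bibitem{BMMT} A.~Bolsinov, V.~Matveev, E.~Miranda, S.~Tabachnikov. Open problems, questions, and challenges in finite-dimensional integrable systems. arXiv:1804.03737.
\bibitem{GT} E.~Gutkin, S.~Tabachnikov. Billiards in Finsler and Minkowski geometries. \emph{J. Geom. Phys.} 40 (2002), 277--301.
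\bibitem{Ha} R.~S.~Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.
\bibitem{Hu} G.~Huang. Interior caustics and rigidity near noncircular ellipses. arXiv:2610.24848.
\bibitem{In} N.~Innami. Convex curves whose points are vertices of billiard triangles. \emph{Kodai Math. J.} 11 (1988), 17--24.
\bibitem{KK} V.~Kaloshin, C.~E.~Koudjinan. Non co-preservation of the $1/2$ \& $1/(2l+1)$-rational caustics along deformations of circles. arXiv:2107.03499.
\bibitem{KZ} V.~Kaloshin, K.~Zhang. Density of convex billiards with rational caustics. \emph{Nonlinearity} 31 (2018), 5214.
\bibitem{OAI} OpenAI. Continuous phase foliations create analytic caustic collars; Rigidity of smooth billiards with a continuous caustic collar. Preprints, September 2026, github.com/openai/math.
\bibitem{PR} S.~Pinto-de-Carvalho, R.~Ram\'irez-Ros. Non-persistence of resonant caustics in perturbed elliptic billiards. \emph{Ergodic Theory Dynam. Systems} 33 (2013).
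\bibitem{Si} K.~F.~Siburg. \emph{The Principle of Least Action in Geometry and Dynamics}. Lecture Notes in Math. 1844, Springer, 2004.
\end{thebibliography}
\end{document}
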